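\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,fullpage,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}

\title{Continuous phase transitions in lattice Higgs models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study fixed length lattice Higgs models on $\Z^3$ in which a compact structure group, such as $U(1)$ or $SU(2)$, is broken to $\Z_2$. For every sufficiently large hopping parameter, we prove that the deconfined phase ends in a continuous transition: there is no latent heat, the order parameter is continuous, and the mass gap tends to zero at a finite gauge coupling. We also show that the $\Z_2$ lattice Higgs model in a half-space of $\Z^4$ has a critical point on its boundary. Both results are deduced from a Lee--Yang theorem for the Ising model with weak even interactions of arbitrary sign.
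\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A massive scaling limit of a lattice gauge theory requires a correlation length that is finite but arbitrarily large in lattice units. One place to look for this is at infinite values of the couplings. Forsstr\"om, Lenells and Viklund~\cite{flv} were motivated by this route when they computed Wilson loop expectations in the $\Z_n$ lattice Higgs model at large inverse temperature $\beta$ and large hopping parameter $\kappa$. The Gaussian limits in~\cite{c,ryz} also follow it.

The other place is a critical point at finite couplings. The phase diagrams of Fradkin and Shenker~\cite{fs} predict whole lines of such points. In particular, suppose that the Higgs field leaves a subgroup $\Z_2$ unbroken. At $\kappa=\infty$ the model is then Wegner's $\Z_2$ gauge theory~\cite{w}, which in three dimensions is dual to the Ising model, and its continuous transition is expected to survive at finite $\kappa$.

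Convergent expansions describe the phases on either side of this line, but they do not reach the line itself. As in~\cite{flv}, one can compare the Higgs model with an Ising model. However, the two differ by many-body interactions of both signs, and the known proofs that the three-dimensional Ising transition is continuous need ferromagnetic pair interactions. In this paper we give an argument that is stable under such perturbations, and use it to prove that the transition is continuous, for abelian and non-abelian groups alike.

\subsection{Preliminary notation}

We write $|x|$ for the supremum norm on $\Z^d$, or for the corresponding distance on the torus $\mathbb T_L^d=(\Z/L\Z)^d$, and $\tau_x$ for translation by $x$. A function of spins $\sigma_x\in\{\pm1\}$ is \emph{even} if it is invariant under $\sigma\mapsto-\sigma$.

A \emph{potential} on a graph is a family $\Phi=(\Phi_X)$ indexed by finite connected vertex sets, where $\Phi_X$ is a real even function of $(\sigma_x)_{x\in X}$. For $b\geq1$ we set
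\[
\|\Phi\|_b\coloneqq\sup_x\sum_{X\ni x}b^{|X|}\|\Phi_X\|_\infty .
\]
The \emph{perturbed Ising model} with couplings $J_{xy}$ and potential $\Phi$ has the weight
\begin{equation}\label{eq:weight}
W(\sigma)=\exp\Bigl(\sum_{xy}J_{xy}\sigma_x\sigma_y+\sum_X\Phi_X(\sigma)\Bigr),
\end{equation}
where the first sum is over edges. On $\Z^d$ and on tori we take $J_{xy}=J$. We let $J_I=J_I(d)$ be the critical coupling when $\Phi=0$, and we let $\beta_W\coloneqq-\frac12\log\tanh J_I(3)\approx0.76$ be Wegner's critical point.

\subsection{The lattice Higgs model and 't Hooft correlations}\label{sec:model}

Let $G$ be a closed subgroup of $U(N)$ that contains $-I$, and put
\[
\rho(U)\coloneqq N^{-1}\Re\tr U,\qquad \rho_2(U)\coloneqq\Re\bigl[(N^{-1}\tr U)^2\bigr].
\]
The gauge field assigns $U_e\in G$ to each positively oriented edge of $\Z^3$, and $U_p$ is the holonomy around the plaquette $p$. The Higgs field takes values $\phi_x\in G/\{\pm I\}$. The action is
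\[
-\beta\sum_p\rho(U_p)-\kappa\sum_{e=(x,y)}\rho_2(\phi_x^{-1}U_e\phi_y).
\]
For $G=U(1)$ or $\Z_{2n}$ this is the abelian Higgs model with charge two. For $G=SU(2)$ the Higgs field is an orthonormal frame of three adjoint scalars.

We use the unitary gauge $\phi\equiv I$. A \emph{local observable} is a real bounded measurable function of finitely many $U_e$ that is invariant under the remaining gauge transformations $U_{(x,y)}\mapsto\zeta_xU_{(x,y)}\zeta_y$, $\zeta_x\in\{\pm1\}$.

In finite volume we use the torus $\mathbb T^3_L$, with $L$ even, and sum over 't Hooft twists. That is, we add signs $k_p\in\{\pm1\}$ whose product over the faces of each cube is $1$, and give $(U,k)$ the density
\begin{equation}\label{eq:gauge}
Z_L^{-1}\exp\Bigl(\beta\sum_pk_p\rho(U_p)+\kappa\sum_e\rho_2(U_e)\Bigr)
\end{equation}
with respect to Haar measure and counting measure. In any box we have $k_p=\prod_{e\in\partial p}z_e$ for some signs $z_e$, and local observables are evaluated at $(z_eU_e)$. Thus $k$ is only a boundary condition. We write $\langle\cdot\rangle_{\beta,\kappa}$ for the limit as $L\to\infty$. The \emph{free energy} is $\lim L^{-3}\log Z_L$.

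The \emph{mass gap} $m(\beta)$ is the supremum of all $\lambda\geq0$ such that, for all local observables $F$ and $F'$,
\[
\sup_x\,e^{\lambda|x|}\,\bigl|\langle F\,\tau_xF'\rangle_{\beta,\kappa}-\langle F\rangle_{\beta,\kappa}\langle F'\rangle_{\beta,\kappa}\bigr|<\infty .
\]
Index the unit cubes by $\Z^3$. If $\pi$ is the set of plaquettes crossed by a simple path of cubes from $a$ to $a'$, then the \emph{'t Hooft correlation} is
\[
\Gamma(a'-a)\coloneqq\langle T_\pi\rangle_{\beta,\kappa},\qquad T_\pi\coloneqq\exp\Bigl(-2\beta\sum_{p\in\pi}\rho(U_p)\Bigr).
\]
It does not depend on the path. It is the observable dual to the Wilson loop, and its long range order signals the condensation of $\Z_2$ flux. The \emph{order parameter} $M(\beta)\geq0$ is defined by
\begin{equation}\label{eq:M}
M^2\coloneqq\lim_{R\to\infty}A_R,\qquad A_R\coloneqq|Q_R|^{-2}\sum_{x,y\in Q_R}\Gamma(x-y),
\end{equation}
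where $Q_R$ is a cube of side $R$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $G$ be as above and let $0<\beta_1<\beta_W<\beta_2$. There are $\kappa_0$ and $C$ such that, for every $\kappa\geq\kappa_0$, the following hold for some $\beta_c=\beta_c(\kappa)\in(\beta_1,\beta_2)$.
\begin{enumerate}
\item The state $\langle\cdot\rangle_{\beta,\kappa}$ exists and is continuous in $\beta\in[\beta_1,\beta_2]$. The free energy is continuously differentiable on this interval.
\item For $\beta\in(\beta_c,\beta_2]$, the function $\Gamma$ decays exponentially and
\[
0<\min\bigl(m(\beta),1\bigr)\leq C(\beta-\beta_c)^{1/3}.
\]
\item The order parameter is continuous on $[\beta_1,\beta_2]$ and vanishes on $[\beta_c,\beta_2]$.
\item As $\kappa\to\infty$ we have $\beta_c(\kappa)\to\beta_W$. For each $\beta'\in[\beta_1,\beta_W)$ and all large $\kappa$, we have $M>0$ on $[\beta_1,\beta']$.
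\end{enumerate}
\end{theorem}

In particular, at every large finite $\kappa$, the correlation length is finite for $\beta\in(\beta_c,\beta_2]$ and diverges as $\beta\downarrow\beta_c$.

Our second result concerns the model of~\cite{flv} with structure group $\Z_2$. For large $\kappa$ it has no bulk transition between the confinement and Higgs regimes~\cite{os,fs}. Consider it on $\Z^3\times\Z_{\geq0}$ with the open boundary of~\cite{v,chung}. Each boundary vertex $x$ gets an extra outward edge, with gauge variable $\sigma_x$ and no Higgs coupling, and each boundary edge gets an extra three-sided plaquette. In unitary gauge the action is
\begin{equation}\label{eq:boundary}
-\beta\sum_pU_p-\kappa\sum_eU_e-\beta\sum_{xy\subset\Z^3\times\{0\}}\sigma_xU_{xy}\sigma_y,\qquad U_e,\sigma_x\in\{\pm1\}.
\end{equation}
We count each cell once, so our $\beta$ and $\kappa$ are twice those of~\cite{flv}. The finite volumes are $\mathbb T_L^3\times\{0,\dots,L\}$.

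\begin{theorem}\label{thm:boundary}
Let $0<\beta_1<J_I(3)$ and let $\beta_2$ be large enough. There are $\kappa_0$ and $c>0$ such that the following hold for $\kappa\geq\kappa_0$. For $\beta\in[\beta_1,\beta_2]$, the law of $\sigma$ under~\eqref{eq:boundary} converges to a measure $\mu_\beta$ that is continuous in $\beta$ and has long range order at $\beta=\beta_2$. There is $\beta_c\in(\beta_1,\beta_2]$ such that, for $\beta\in[\beta_1,\beta_c)$, the function $\mu_\beta(\sigma_0\sigma_x)$ decays exponentially and
\[
\sum_x|\mu_\beta(\sigma_0\sigma_x)|^{1/2}\geq c/(\beta_c-\beta).
\]
\end{theorem}

Both theorems rest on the following stability result.

\begin{theorem}\label{thm:ising}
Let $d\geq2$, let $0<J_0<J_I(d)$, and let $J_1$ be larger than a constant depending on $d$. There are $b,\varepsilon,c>0$ with the following property. For $J\in[J_0,J_1]$, let $\Phi(J)$ be a translation invariant potential on $\Z^d$ whose terms are continuously differentiable in $J$, and assume that $\|\Phi(J)\|_b+\|\partial_J\Phi(J)\|_b\leq\varepsilon$.
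\begin{enumerate}
\item For each $J$, all translation invariant Gibbs states agree on even functions. Hence exactly one of them, $\mu_J$, is invariant under $\sigma\mapsto-\sigma$. It is continuous in $J$, and the pressure is continuously differentiable in $J$.
\item The state $\mu_{J_1}$ has long range order. There is $J_c\in(J_0,J_1]$ such that, for $J\in[J_0,J_c)$, the function $\mu_J(\sigma_0\sigma_x)$ decays exponentially and
\[
\sum_x|\mu_J(\sigma_0\sigma_x)|^{1/2}\geq c/(J_c-J).
\]
\item For each $J'<J_I$, we have $J_c>J'$ if $\varepsilon$ is small enough.
\end{enumerate}
\end{theorem}

The main tool is an extension of the circle theorem.

\begin{theorem}\label{thm:LY}
Let $J_*>0$ and $K\coloneqq4/(1-e^{-2J_*})$. On any finite graph, if $J_{xy}\geq J_*$ for all edges and $\|\Phi\|_{2K}\leq1/4$, then
\[
\sum_\sigma W(\sigma)\,e^{\sum_xh_x\sigma_x}\neq0\qquad\text{whenever }\Re h_x>0\text{ for all }x.
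\]
\end{theorem}

\begin{remark}
We do not prove that $M>0$, or that Wilson loops obey an area law, for every $\beta<\beta_c$, and we do not construct the scaling limit at $\beta_c$. The bulk Higgs transition of the model in~\cite{flv} at large $\beta$ is also not covered. There a vortex is suppressed only by its own size, but it changes the couplings on a whole spanning surface, so the effective potential is not small in $\|\cdot\|_b$.
\end{remark}

\subsection{Relation to other work}

Rigorous results on the phase diagram of lattice Higgs models go back to~\cite{os} and are reviewed in~\cite{bn}. Among recent works, \cite{f} distinguishes the phases of the $U(1)$ model with charge $k$ in dimensions four and higher, and~\cite{cy} proves a mass gap in a part of the Higgs regime. These papers work away from the transitions. Except for models that reduce exactly to a ferromagnetic spin system, we know of no earlier proof of a critical point in a three-dimensional lattice gauge theory with a continuous or non-abelian group. The boundary transition in Theorem~\ref{thm:boundary} was predicted and studied numerically in~\cite{v,chung}.

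For the unperturbed Ising model, the transition is sharp~\cite{abf,dct}, the magnetization is continuous~\cite{ads}, and Theorem~\ref{thm:ising}(i) is due to Bodineau~\cite{bo} and Raoufi~\cite{ra}. Those proofs rely on correlation inequalities and graphical representations, and ours is different even when $\Phi=0$. In two dimensions, much more is known about weak finite range perturbations~\cite{ggm,oai}, by methods specific to the planar model.

Circle theorems with many-body interactions appear in~\cite{sf,lr}. For potentials of bounded range, a statement like Theorem~\ref{thm:LY} can be obtained from Asano contraction~\cite{as} and Ruelle's description of the interior of the set of Lee--Yang polynomials~\cite{ru}. Gauge theories produce potentials of unbounded range, which we treat by an induction in the style of Dobrushin~\cite{do}.

The link between first order transitions and zeros of the partition function is classical; see~\cite{ly,bbckk}. Our inequality~\eqref{eq:three} is related to the Rayleigh inequalities for stable polynomials~\cite{br}. We use it much as Glimm and Jaffe~\cite{gj} used the Lebowitz inequality.

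\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:LY} proves Theorem~\ref{thm:LY} together with bounds on ratios of partition functions, and Section~\ref{sec:cov} turns these into covariance inequalities. Section~\ref{sec:coex} excludes phase coexistence. The idea is that two coexisting phases with different magnetizations could be tilted, by a local even perturbation, into a first order transition at non-zero field. Section~\ref{sec:div} shows that the correlation length diverges. Sections~\ref{sec:dual} and~\ref{sec:RP} treat the gauge theory, and Section~\ref{sec:proofs} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Zero-free weights}

Let $V$ be a finite set and let $\D$ be the open unit disc. For complex functions $W$ and $f$ on $\{\pm1\}^V$, define
\[
Z[f](z)\coloneqq\sum_\sigma f(\sigma)W(\sigma)\prod_{x\colon\sigma_x=-1}z_x,\qquad Z\coloneqq Z[1].
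\]
A superscript $S\subseteq V$ means that $z_x=0$ for $x\in S$, which pins these spins to $+1$. We call $W$ \emph{zero-free} if $Z\neq0$ on $\D^V$.

By the theorem of Lee and Yang~\cite{ly}, the weight~\eqref{eq:weight} is zero-free when $\Phi=0$ and all $J_{xy}\geq0$. By Asano contraction, a product of zero-free weights is zero-free~\cite[Proposition~2(c)]{ru}. The next lemma is also contained in~\cite{ru}.

\begin{lemma}\label{lem:poly}
\begin{enumerate}
\item Let $W$ be zero-free, let $X\subseteq V$, and let $f$ be the indicator of one configuration on $X$. Then $|Z[f]|\leq|Z^X|$ on $\D^V$.
\item Let $W$ be real and even, and assume that $Z^x\neq0$ on $\D^V$ for some $x$. Then $|Z-Z^x|\leq|z_x||Z^x|$ on $\D^V$. In particular, $W$ is zero-free.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $T$ be the set of negative spins of the configuration. Set $z_x=0$ on $X\smallsetminus T$ and replace $z_x$ by $wz_x$ on $T$. This gives a polynomial in $w$ of degree at most $|T|$ with no zeros in $|w|\leq1$. Its constant term is $Z^X$, and the coefficient of $w^{|T|}$ is $Z[f]$. The claim follows by considering the product of the roots.

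(ii) Let $Q=Z^x$. Since $W$ is even, $Z=Q+z_xQ^\dagger$, where $Q^\dagger(z)=Q(1/z)\prod_{y\neq x}z_y$. For $r<1$, the real polynomial $Q_r(z)=Q(rz)$ has no zeros on the closed polydisc, and $|Q_r^\dagger|=|Q_r|$ when all $|z_y|=1$. The maximum principle gives $|Q_r^\dagger|\leq|Q_r|$ on the polydisc. Let $r\to1$.
\end{proof}

\subsection{Gibbs states}

Let $H$ be an absolutely summable, translation invariant interaction on $\Z^d$, with weight $e^H$. Let $P(H)$ be its pressure and $\cG$ its set of translation invariant Gibbs states. For a local function $f$, we write $H+f$ for the interaction with all translates of $f$ added. We use the following facts~\cite{is,ge}. The elements of $\cG$ are the tangent functionals to the convex function $P$, so that
\begin{equation}\label{eq:tangent}
\lim_{\eta\downarrow0}\frac{P(H+\eta f)-P(H)}{\eta}=\max_{\mu\in\cG}\mu(f).
\end{equation}
The ergodic components of an element of $\cG$ belong to $\cG$. Finally, if interactions on $\Z^d$, or on growing tori, converge term by term with uniformly small tails, then every limit of their Gibbs states is a Gibbs state of the limiting interaction.

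\subsection{The cluster expansion}

In a finite graph, call connected vertex sets \emph{polymers}, and call two polymers compatible if their union is not connected. Given activities $w(P)\in\mathbb C$, let $\Xi$ be the sum of $\prod w(P)$ over all families of pairwise compatible polymers. A \emph{cluster} $\mathcal C$ is a multiset of polymers with connected union, and $|\mathcal C|$ is the sum of their sizes.

\begin{lemma}[Koteck\'y and Preiss~\cite{kp}]\label{lem:KP}
Given $\lambda\geq1$, $\varepsilon>0$ and a bound on the degrees, there is $\eta>0$ with the following property. If $|w(P)|\leq\eta^{|P|}$ for all $P$, then $\Xi=\exp\sum_{\mathcal C}w^T(\mathcal C)$, where $w^T(\mathcal C)$ is a combinatorial real coefficient times $\prod_{P\in\mathcal C}w(P)$. Moreover, for each vertex $p$,
\[
\sum_{\mathcal C\text{ covering }p}\lambda^{|\mathcal C|}\sup|w^T(\mathcal C)|\leq\varepsilon,
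\]
where the supremum is over all such activities.
\end{lemma}

\section{A Lee--Yang theorem}\label{sec:LY}

In this section, $J_*$ and $K$ are as in Theorem~\ref{thm:LY}. For the induction we have to allow some weak couplings.

\begin{definition}
Consider the weight~\eqref{eq:weight} on a finite graph with vertex set $V$, where $X$ ranges over a family $\cA$ of connected sets. The system is \emph{admissible} if $\|\Phi\|_{2K}\leq1/4$, all couplings are non-negative, and $J_{xy}\geq J_*$ whenever $x$ and $y$ are neighbors in a common $X\in\cA$.
\end{definition}

Removing sets from $\cA$ preserves admissibility. Theorem~\ref{thm:LY} is part (i) of the next proposition, with $z_x=e^{-2h_x}$.

\begin{proposition}\label{prop:LY}
For every admissible system, the following hold on $\D^V$.
\begin{enumerate}
\item $Z\neq0$.
\item If $J_{xy}\geq J_*$, then $|Z^{\{x,y\}}|\leq K|Z^x|$.
\item Let $X\ni u$ be connected, with all couplings inside $X$ at least $J_*$, and let $f$ depend only on the spins in $X$. Then $|Z^u[f]|\leq(2K)^{|X|}\|f\|_\infty|Z^u|$.
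\end{enumerate}
\end{proposition}

\begin{proof}
First, (i) and (ii) imply (iii). Summing over the configurations on $X$, Lemma~\ref{lem:poly}(i) gives $|Z^u[f]|\leq2^{|X|}\|f\|_\infty|Z^X|$. Since (ii) also holds when other variables are zero, we can apply it along a spanning tree of $X$ to get $|Z^X|\leq K^{|X|}|Z^u|$.

We prove (i) and (ii) by induction on $|\cA|$, for all admissible couplings at once. Assume that the proposition holds for smaller families. For $x\in V$, let $\cA_x$ consist of the sets in $\cA$ that do not contain $x$. Restore the other sets one at a time. If $\mathcal B$ is the current family and $X\ni x$ is the next set, then (iii) for $\mathcal B$ gives
\[
Z^x_{\mathcal B\cup\{X\}}=Z^x_{\mathcal B}+Z^x_{\mathcal B}[e^{\Phi_X}-1]=(1+u_X)Z^x_{\mathcal B},\qquad|u_X|\leq2(2K)^{|X|}\|\Phi_X\|_\infty .
\]
Since $\sum_{X\ni x}|u_X|\leq1/2$, it follows that
\begin{equation}\label{eq:compare}
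\tfrac12|Z^x_{\cA_x}|\leq|Z^x_\cA|\leq2|Z^x_{\cA_x}|\qquad\text{on }\D^V .
\end{equation}

If $\cA$ is empty, then (i) is the theorem of Lee and Yang. Otherwise, choose $x$ in some set of $\cA$. Then $Z^x_{\cA_x}\neq0$ by induction, so $Z^x_\cA\neq0$ by~\eqref{eq:compare}, and Lemma~\ref{lem:poly}(ii) gives (i). Thus (i) holds for all admissible systems with at most $|\cA|$ sets.

Now let $J_{xy}\geq J_*$. No set of $\cA_x$ contains the edge $xy$, so the system $\cA_x$ stays admissible when $J_{xy}$ is lowered by $J_*$. Let $Y_\pm$ be the parts of the polynomial of the lowered system with $\sigma_x=1$ and $\sigma_y=\pm1$. By (i) and Lemma~\ref{lem:poly}(i), we have $|Y_-|\leq|Y_+|$. Therefore
\[
|Z^x_{\cA_x}|=|e^{J_*}Y_++e^{-J_*}Y_-|\geq(1-e^{-2J_*})|Z^{\{x,y\}}_{\cA_x}| .
\]
Using~\eqref{eq:compare} twice, once with $z_y=0$, we obtain (ii).
\end{proof}

\section{Covariance inequalities}\label{sec:cov}

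In this section, $\langle\cdot\rangle$ is the zero field expectation of a system satisfying the hypotheses of Theorem~\ref{thm:LY}. We put $g(x,y)\coloneqq|\langle\sigma_x\sigma_y\rangle|^{1/2}$.

\begin{proposition}\label{prop:cov}
Let $f$ and $f'$ be real even functions of the spins in connected sets $X\ni u$ and $Y\ni v$, respectively. Then, for all vertices $x$ and $y$,
\begin{align}
|\Cov(f,\sigma_x\sigma_y)|&\leq4(2K)^{|X|}\|f\|_\infty\,g(x,y)\,g(x,u)\,g(u,y),\label{eq:three}\\
|\Cov(f,f')|&\leq(12K)^{|X|+|Y|}\|f\|_\infty\|f'\|_\infty\,|\langle\sigma_u\sigma_v\rangle| .\label{eq:even}
\end{align}
\end{proposition}

\begin{proof}
Let $C_f=(2K)^{|X|}\|f\|_\infty$. By continuity, Proposition~\ref{prop:LY}(iii) extends to the closed polydisc. For real $s$, the factor $1+is\sigma_x$ corresponds, up to a constant, to the point $z_x=(1-is)/(1+is)$ on the unit circle. Hence, for real $s$ and $t$,
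\begin{equation}\label{eq:sources}
\bigl|\langle f\,(1+\sigma_u)(1+is\sigma_x)(1+it\sigma_y)\rangle\bigr|\leq C_f\bigl|1-st\langle\sigma_x\sigma_y\rangle+is\langle\sigma_x\sigma_u\rangle+it\langle\sigma_u\sigma_y\rangle\bigr| .
\end{equation}
This is also true when some of $u,x,y$ coincide.

Apply~\eqref{eq:sources} to $f-\langle f\rangle$. The real part of the expectation on the left is $-st\Cov(f,\sigma_x\sigma_y)$. If $g(x,y)=0$, let $s=t\to\infty$ to see that the covariance vanishes. Otherwise, choose $s$ and $t$ with $st\langle\sigma_x\sigma_y\rangle=1$. Then
\[
|\Cov(f,\sigma_x\sigma_y)|\leq2C_f\,g(x,y)^2\bigl(|s|g(x,u)^2+|t|g(u,y)^2\bigr).
\]
Taking the infimum subject to $|st|=g(x,y)^{-2}$ gives~\eqref{eq:three}. Taking instead $t=0$ and $s\to\infty$ in~\eqref{eq:sources}, we get
\begin{equation}\label{eq:one}
|\langle f\sigma_u\sigma_x\rangle|\leq C_f|\langle\sigma_u\sigma_x\rangle| .
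\end{equation}

For~\eqref{eq:even}, fix a spanning tree of $Y$. For a set $S$ of its edges, let $1_S$ be the indicator that the two spins agree on each edge of $S$. By M\"obius inversion, $f'=\sum_Sc_S1_S$ with $\sum_S|c_S|\leq3^{|Y|}\|f'\|_\infty$. The conditional measure $\langle\cdot\rangle_S$ is obtained by sending the couplings on $S$ to infinity, so it satisfies~\eqref{eq:three}. If $S'=S\cup\{xy\}$, then
\begin{align*}
\langle1_{S'}\rangle\,\bigl|\langle f\rangle_{S'}-\langle f\rangle_S\bigr|
&=\tfrac12\langle1_S\rangle\,|\Cov_S(f,\sigma_x\sigma_y)|\\
&\leq2C_f\,\bigl|\langle1_S\sigma_u\sigma_x\rangle\langle1_S\sigma_u\sigma_y\rangle\bigr|^{1/2}
\leq2C_f(2K)^{|Y|}|\langle\sigma_u\sigma_v\rangle| .
\end{align*}
The last step is~\eqref{eq:one} at the vertex $v$, applied to $1_S\sigma_x\sigma_v$ and to $1_S\sigma_y\sigma_v$.

We have $\Cov(f,1_S)=\langle1_S\rangle(\langle f\rangle_S-\langle f\rangle)$, and $\langle1_S\rangle$ decreases as $S$ grows. Adding the edges of $S$ one at a time therefore gives $|\Cov(f,1_S)|\leq2|Y|C_f(2K)^{|Y|}|\langle\sigma_u\sigma_v\rangle|$. Since $2|Y|\leq2^{|Y|}$, this proves~\eqref{eq:even}.
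\end{proof}

\section{Absence of phase coexistence}\label{sec:coex}

From now on we work in the setting of Theorem~\ref{thm:ising}, with
\[
J_*\coloneqq J_0/2,\qquad b\coloneqq12K,\qquad\varepsilon\leq1/8 .
\]
In this section, we fix $J\in[J_0,J_1]$ and let $H$ be the corresponding interaction.

\begin{proposition}\label{prop:unique}
All $\mu\in\cG$ agree on even local functions.
\end{proposition}

The proof uses two bounds on second derivatives of the pressure in a field. We prove them in a box $\Lambda$, keeping only the terms supported in $\Lambda$. They pass to the limit in the sense of distributions.

\begin{lemma}\label{lem:hh}
Let $f$ be a real even local function. If $\eta>0$ is small enough, depending on $f$, then $\partial_h^2P(H+\eta f+h\sigma_0)\leq1/h$ for all $h>0$.
\end{lemma}

\begin{proof}
Regard $f$ as a function on a cube. For small $\eta$, Theorem~\ref{thm:LY} applies to $H+\eta f$. Hence the partition function is a constant times $e^{h|\Lambda|}\prod_{j=1}^{|\Lambda|}(1-w_j)$, where $w_j=e^{-2h}\zeta_j$ and $|\zeta_j|\leq1$. Its logarithmic derivative is the total magnetization, so
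\[
\sum_j\frac{1-|w_j|^2}{|1-w_j|^2}=\Re\sum_j\frac{1+w_j}{1-w_j}\leq|\Lambda| .
\]
The second logarithmic derivative is thus at most
\[
\sum_j\frac{4|w_j|}{|1-w_j|^2}\leq\frac{4e^{-2h}}{1-e^{-4h}}\,|\Lambda|\leq\frac{|\Lambda|}{h}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tt}
For each real even local function $f$ there are $c,C>0$ such that $\partial_t^2P(H+tf+h\sigma_0)\leq C/h$ whenever $0<h\leq1$ and $|t|\leq ch$.
\end{lemma}

\begin{proof}
Let $f$ be supported in a cube $B\ni0$, let $\delta=J_*/|B|$, and consider the weight
\[
w(\sigma)=\exp\Bigl(\delta\sum_{xy\subset B}\sigma_x\sigma_y+tf(\sigma)+\tfrac h2\sigma_0\Bigr)
\]
on $B$. At $t=0$ its polynomial is $e^{h/2}(Q+e^{-h}z_0Q^\dagger)$, with $|Q^\dagger|\leq|Q|$ as in Lemma~\ref{lem:poly}(ii). By Proposition~\ref{prop:LY}(ii), applied with $\delta$ in place of $J_*$ and with no potential, $|Q|$ is bounded below on $\D^B$ by a positive constant. The polynomial therefore has modulus at least a constant times $h$. Turning on a complex $t$ changes it by $O(|t|)$. Thus $w$ is zero-free for complex $|t|\leq2ch$, for some $c>0$.

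The full weight in $\Lambda$ is the product of three factors:
\begin{itemize}
\item the translates of $w$ that are supported in $\Lambda$;
\item a weight~\eqref{eq:weight} with all couplings at least $J-J_*\geq J_*$;
\item a field of at least $h/2$ at every vertex.
\end{itemize}
By Theorem~\ref{thm:LY} and Asano contraction, the partition function $\mathcal Z(t)$ has no zeros in $|t|\leq2ch$. The function $\psi(t)=|\Lambda|^{-1}\log(\mathcal Z(t)/\mathcal Z(0))$ is analytic there, with $\psi(0)=0$ and $\Re\psi\leq2ch\|f\|_\infty$. The Borel--Carath\'eodory inequality gives $|\psi''|\leq C/h$ on $|t|\leq ch$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
We first show that $|\mu(\sigma_0)|$ is the same for all ergodic $\mu\in\cG$. Let $m_-$ and $m_+$ be its infimum and supremum. Let $\bar\sigma_R$ be the average spin in a cube of side $R$. By~\eqref{eq:tangent}, for $x>0$,
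\[
F_R(x)\coloneqq\max_{\mu\in\cG}\bigl(x\mu(\sigma_0)-\mu(|\bar\sigma_R|)\bigr)=\lim_{\eta\downarrow0}\frac{P(H-\eta|\bar\sigma_R|+\eta x\sigma_0)-P(H)}{\eta}.
\]
The function $|\bar\sigma_R|$ is even and local. Lemma~\ref{lem:hh} thus shows that $F_R(x)-x\log x$ is concave, for every $R$.

Along $R=2^n$, the quantity $\mu(|\bar\sigma_R|)$ decreases to $\mu(|\bar\sigma|)$, where $\bar\sigma$ is the ergodic average. So $F_R$ increases to
\[
F(x)=\sup_{\mu\in\cG}\mu(x\bar\sigma-|\bar\sigma|)=\begin{cases}(x-1)m_-&\text{if }0<x\leq1,\\(x-1)m_+&\text{if }x\geq1.\end{cases}
\]
Here we used the ergodic decomposition and the invariance of $\cG$ under $\sigma\mapsto-\sigma$. Since $F(x)-x\log x$ is concave, the slope of $F$ cannot jump upwards at $x=1$. Hence $m_-=m_+$.

Now let $f$ be a real even local function. By the first step and the same symmetry,
\[
\lim_{\eta\downarrow0}\frac{P(H+\eta yf+\eta\sigma_0)-P(H)}{\eta}=\max_{\mu\in\cG}\bigl(\mu(\sigma_0)+y\mu(f)\bigr)=m_++\max_{\mu\in\cG}y\mu(f).
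\]
By Lemma~\ref{lem:tt}, the left-hand side has second derivative at most $C$ on $|y|<c$. The right-hand side therefore has no corner at $y=0$. This means that $\mu(f)$ is constant on $\cG$.
\end{proof}

\section{Divergence of the correlation length}\label{sec:div}

We transfer $\Phi(J)$ to $\mathbb T^d_L$ by keeping the terms with $|X|<L/2$. By Proposition~\ref{prop:unique}, the torus measures converge to the unique flip invariant state $\mu_J\in\cG$. In particular, Proposition~\ref{prop:cov} holds for $\mu_J$. For a translation invariant measure on the torus and $\lambda\geq0$, define
\[
g(x)\coloneqq|\langle\sigma_0\sigma_x\rangle|^{1/2},\qquad S_L(\lambda)\coloneqq\sum_xe^{\lambda|x|}g(x),\qquad D_L(\lambda)\coloneqq S_L(\lambda)-S_L(0).
\]

\begin{lemma}\label{lem:riccati}
Consider a continuously differentiable path of translation invariant systems on $\mathbb T_L^d$ that satisfy the hypotheses of Theorem~\ref{thm:LY}. Let the potential $\Psi$ be the derivative of the exponent in~\eqref{eq:weight} along the path, edge terms included, and assume that $2\|\Psi\|_{2K}\leq C$. Then $1/S_L(\lambda)$ is $C$-Lipschitz along the path, and almost everywhere
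\[
|D_L(\lambda)'|\leq C\,D_L(\lambda)\bigl(2S_L(0)+D_L(\lambda)\bigr).
\]
\end{lemma}

\begin{proof}
The derivative of $\langle\sigma_0\sigma_x\rangle$ is $\sum_X\Cov(\Psi_X,\sigma_0\sigma_x)$. By~\eqref{eq:three}, its modulus is at most $2Cg(x)\sum_ug(u)g(x-u)$. Differentiating $(g(x)^2+\eta)^{1/2}$ and letting $\eta\downarrow0$, we see that $g(x)$ is Lipschitz, with
\[
|g(x)'|\leq C\sum_ug(u)g(x-u).
\]
Multiply by $e^{\lambda|x|}$ or by $e^{\lambda|x|}-1$, sum over $x$, and use $|x|\leq|u|+|x-u|$. This gives $|S_L(\lambda)'|\leq CS_L(\lambda)^2$ and $|D_L(\lambda)'|\leq C(S_L(\lambda)^2-S_L(0)^2)$.
\end{proof}

\begin{proposition}\label{prop:div}
If $\varepsilon$ is small enough, then parts (ii) and (iii) of Theorem~\ref{thm:ising} hold.
\end{proposition}

\begin{proof}
Write $S_L(J,\lambda)$ and $D_L(J,\lambda)$ to show the dependence on $J$. Apply Lemma~\ref{lem:riccati} to the path parametrized by $J$. The functions $1/S_L(J,0)$, and hence also
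\[
r(J)\coloneqq\liminf_{L\to\infty}1/S_L(J,0),
\]
are $C$-Lipschitz, with $C=C(d,J_0)$.

Let $J'\in[J_0,J_I)$. For the unperturbed model with $J\leq J'$, the two-point function on tori decays exponentially, uniformly in $L$ and $J$. This follows from sharpness and the Simon--Lieb inequality~\cite{abf,dct}. So for that model $S_L(J,\lambda_0)\leq A_0$, for some $A_0$ and $\lambda_0>0$ depending on $J'$. Along the path $s\Phi(J)$, $s\in[0,1]$, Lemma~\ref{lem:riccati} gives
\begin{equation}\label{eq:start}
1/S_L(J,\lambda_0)\geq1/A_0-2\varepsilon\qquad\text{for }J\in[J_0,J'].
\end{equation}
We take $\varepsilon$ so small that the right-hand side is positive for $J'=J_0$.

Suppose that $r>0$ on $[J_0,J]$. By the uniform Lipschitz bound, there is $A$ such that $S_L(\cdot,0)\leq A$ on this interval for all large $L$. By~\eqref{eq:start} and convexity in $\lambda$, we have $D_L(J_0,\lambda)=O(\lambda)$ uniformly in $L$. As long as $D_L\leq1$, Lemma~\ref{lem:riccati} gives $|D_L'|\leq C(2A+1)D_L$. By Gr\"onwall's inequality, $D_L(J,\lambda)\leq1$ for some $\lambda>0$ and all large $L$. Letting $L\to\infty$, we conclude that $\mu_J(\sigma_0\sigma_x)$ decays exponentially and that
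\begin{equation}\label{eq:r}
\sum_x|\mu_J(\sigma_0\sigma_x)|^{1/2}=1/r(J).
\end{equation}

At $J_1$ the Peierls argument applies. Indeed, $\Phi_X$ is even and $X$ is connected, so flipping the spins inside a contour changes $\Phi_X$ only if $X$ contains an edge that crosses the contour. The total change is at most $2\varepsilon$ per edge. Hence $\cG$ contains a state with positive magnetization, and by Proposition~\ref{prop:unique} the state $\mu_{J_1}$ has long range order.

It follows that $r$ has a first zero $J_c\in(J_0,J_1]$. Since $r(J)\leq C(J_c-J)$, part (ii) follows from~\eqref{eq:r}. Part (iii) follows from~\eqref{eq:start}.
\end{proof}

\section{From the Higgs model to a spin model}\label{sec:dual}

In this section, we return to the model of Section~\ref{sec:model}. We place a spin $\sigma_a$ in each cube $a$. For a plaquette $p$, we write $\sigma_p$ for the product of the two adjacent spins. We define $J=J(\beta)$ by $e^{-2J}=\tanh\beta$. After decreasing $\beta_1$ if necessary, $J_0\coloneqq J(\beta_2)$ and $J_1\coloneqq J(\beta_1)$ are as in Theorem~\ref{thm:ising}.

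\begin{proposition}\label{prop:dual}
For each sufficiently small $\varepsilon>0$ and all $\kappa\geq\kappa_0(\varepsilon)$, there are potentials $\Phi(J)$ satisfying the hypotheses of Theorem~\ref{thm:ising} such that the following hold for $\beta\in[\beta_1,\beta_2]$.
\begin{enumerate}
\item The free energy is the pressure of the perturbed Ising model plus a smooth function of $\beta$.
\item The state $\langle\cdot\rangle_{\beta,\kappa}$ exists and is continuous in $\beta$. For disjoint $\pi_1,\dots,\pi_n$ with endpoints $a_i,a_i'$, we have $\langle\prod_iT_{\pi_i}\rangle_{\beta,\kappa}=\mu_J(\prod_i\sigma_{a_i}\sigma_{a_i'})$.
\item If $\Gamma$ decays exponentially, then $m(\beta)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Duality.} Let $\omega(V)$ equal $1$, $1/2$ or $0$ according as $\rho(V)$ is positive, zero or negative. Then $\omega(V)+\omega(-V)=1$. Let $\nu$ be the probability measure on $G$ with density proportional to $\omega e^{\kappa\rho_2}$. It is invariant under inversion. Since $\rho_2$ attains its maximum only at $\pm I$, the measure $\nu$ converges weakly to the point mass at $I$ as $\kappa\to\infty$.

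Write $U_e=z_eV_e$ with $z_e=\pm1$, and absorb $\prod_{e\in\partial p}z_e$ into $k_p$. Then the $V_e$ have the reference measure $\nu$, and we let $\E$ denote expectation for independent $V_e$ with this law. The constraint at the cube $a$ equals $\frac12\sum_{\sigma_a}\prod_{p\in\partial a}\sigma_a^{(1-k_p)/2}$. Summing over $k$ shows that, up to a factor independent of $\beta$,
\begin{equation}\label{eq:dual}
Z_L=\sum_\sigma\E\prod_p\alpha_p,\qquad\alpha_p\coloneqq e^{\beta\rho(V_p)}+\sigma_pe^{-\beta\rho(V_p)} .
\end{equation}
Inserting $T_\pi$ changes the sign of $\beta$ on $\pi$. This multiplies $\alpha_p$ by $\sigma_p$ for each $p\in\pi$, and so inserts $\sigma_a\sigma_{a'}$.

\emph{The potential.} Write $\alpha_p=\alpha_p^0(1+\gamma_p)$, where
\[
\alpha_p^0\coloneqq e^\beta+\sigma_pe^{-\beta}=(2\sinh2\beta)^{1/2}e^{J\sigma_p}.
\]
For $\beta$ in a fixed complex neighborhood of $[\beta_1,\beta_2]$, we have $|\gamma_p|\leq C(1-\rho(V_p))$. This bound is at most $2C$, and its expectation tends to zero as $\kappa\to\infty$.

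Call two plaquettes adjacent if they share an edge. Then $\E\prod_p(1+\gamma_p)$ is a polymer partition function with activities $w(P)=\E\prod_{p\in P}\gamma_p$. Any set of $n$ plaquettes contains at least $n/13$ that are pairwise non-adjacent, and the corresponding factors are independent. Hence $\E\prod_{p\in P}|\gamma_p|\leq\eta^{|P|}$ for all sets $P$, with $\eta\to0$ as $\kappa\to\infty$, uniformly in $\sigma$, $\beta$ and $L$.

For a cluster $\mathcal C$, let $X(\mathcal C)$ be the set of cubes that contain an edge of one of its plaquettes. This set is connected and has at most $16|\mathcal C|$ elements. The term $w^T(\mathcal C)$ is an even function of the spins in $X(\mathcal C)$, and it is real for real $\beta$. Let $\Phi^L_X$ be the sum of these terms over the clusters with $X(\mathcal C)=X$. By Lemma~\ref{lem:KP} and Cauchy's estimate in $\beta$, the norms $\|\Phi^L\|_b$ and $\|\partial_J\Phi^L\|_b$ tend to zero as $\kappa\to\infty$, uniformly in $L$.

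For $|X|<L/2$, the term $\Phi_X^L$ does not depend on $L$. This defines $\Phi$ on $\Z^3$ and proves (i). The weight of $\sigma$ in~\eqref{eq:dual} is now seen to be positive. Every limit point of the resulting measures is a flip invariant element of $\cG$, so they converge to $\mu_J$. This proves the formula in (ii).

\emph{Local observables.} Let $F$ be supported in a box, and let $B$ be the set of plaquettes in that box. After the change of variables, $F$ is a bounded function of the variables $V_e$ and $k_p$ in the box. Inserting $F$ in~\eqref{eq:dual} therefore replaces $\prod_{p\in B}(1+\gamma_p)$ by a bounded function $\hat F$ of these $V_e$ and of $(\sigma_p)_{p\in B}$.

Let $F'$ be a second observable, with $B'$ disjoint from $B$. Inserting $(1+tF)(1+t'F')$ gives the polymer partition function with activities
\[
w(P)+tw_F(P)+t'w_{F'}(P)+tt'w_{FF'}(P).
\]
Here $w_F(P)=\E[\hat F\prod_{p\in P\smallsetminus B}\gamma_p]$ if $P\supseteq B$, and $w_F(P)=0$ otherwise. The other two terms are defined in the same way, using $B'$ and $B\cup B'$.

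For small complex $t$ and $t'$, these activities are at most $(2\eta)^{|P|}$, and the allowed size of $t$ and $t'$ does not change when $F'$ is translated. Lemma~\ref{lem:KP} gives terms $\Phi^L_X(t,t')$ that are analytic in $(t,t')$. Fix cubes $u$ and $v$ adjacent to $B$ and $B'$. Then $\Phi^L_X$ depends on $t$ only if $u\in X$, and on $t'$ only if $v\in X$. Differentiating the logarithm of the partition function at $t=t'=0$ and letting $L\to\infty$, we find
\begin{align*}
\langle F\rangle_{\beta,\kappa}&=\sum_{X\ni u}\mu_J(\partial_t\Phi_X),\\
\langle FF'\rangle_{\beta,\kappa}-\langle F\rangle_{\beta,\kappa}\langle F'\rangle_{\beta,\kappa}&=\sum_{X\ni u,\;Y\ni v}\Cov_{\mu_J}(\partial_t\Phi_X,\partial_{t'}\Phi_Y)+\sum_{X\ni u,v}\mu_J(\partial_t\partial_{t'}\Phi_X).
\end{align*}
By Cauchy's estimate, the derivatives in these sums have bounded $\|\cdot\|_b$ norms, uniformly in $L$. This justifies the limit. The first formula completes the proof of (ii), since $\mu_J$ is continuous in $J$ by uniqueness. By~\eqref{eq:even}, the second expression is at most $C_{F,F'}(|\Gamma(u-v)|+b^{-|u-v|})$ in modulus, which proves (iii).
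\end{proof}

\section{Reflection positivity}\label{sec:RP}

We need two consequences of reflection positivity in lattice planes. In both, $\kappa$ is as in Proposition~\ref{prop:dual}.

\begin{lemma}\label{lem:spectral}
If $\Gamma$ decays exponentially and $0<\lambda<m(\beta)$, then $\Gamma(x)^2\leq e^{-\lambda(|x|-1)}$ for all $x\neq0$.
\end{lemma}

\begin{proof}
Let $\Theta$ be reflection in the plane $x_1=0$. On the torus, conditionally on the variables in the two reflecting planes, the two halves of~\eqref{eq:gauge} are independent mirror images in law. Hence $(F,F')\coloneqq\langle\Theta F\cdot F'\rangle_{\beta,\kappa}$ is a positive semidefinite form on the local observables supported in $\{x_1\geq0\}$.

Let $\pi$ join two cubes $a$ and $a'$ within the slab $0\leq x_1\leq1$, and put $F=T_\pi-\langle T_\pi\rangle_{\beta,\kappa}$. By the Cauchy--Schwarz inequality, the sequence $q(n)=(\tau_{ne_1}F,\tau_{ne_1}F)$ is log-convex. By the definition of $m$, it is $O(e^{-2\lambda n})$. Therefore $q(n)\leq q(0)e^{-2\lambda n}$. Proposition~\ref{prop:dual}(ii) gives $q(0)\leq1$.

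Let $y_1\geq0$. Splitting the translation by $y_1$ between the two arguments and using Cauchy--Schwarz again, we get $|(F,\tau_yF)|\leq e^{-\lambda y_1}$. In terms of spins, this reads
\[
\bigl|\mu_J(\sigma_{a-e_1}\sigma_{a+y}\,\sigma_{a'-e_1}\sigma_{a'+y})-\Gamma(a'-a)^2\bigr|\leq e^{-\lambda y_1}.
\]
Send $a'$ to infinity within the slab. By~\eqref{eq:even}, the left-hand side tends to $\Gamma(y+e_1)^2$. The lattice symmetries of~\eqref{eq:gauge} give the claim for all $x\neq0$.
\end{proof}

\begin{lemma}\label{lem:IR}
There is $C=C(\beta_2)$ such that $M^2\leq A_R\leq M^2+C/R$ for all $R$ and all $\beta\in[\beta_1,\beta_2]$.
\end{lemma}

\begin{proof}
Define $J'>0$ by $\tanh J'=\theta\coloneqq e^{-2\beta_2}$. Then $\alpha_pe^{-J'\sigma_p}$ is a positive constant times
\[
\bigl(e^{\beta\rho(V_p)}-\theta e^{-\beta\rho(V_p)}\bigr)+\sigma_p\bigl(e^{-\beta\rho(V_p)}-\theta e^{\beta\rho(V_p)}\bigr),
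\]
and both brackets are non-negative.

Fix a reflection of the torus in lattice planes. These planes bisect edges of the dual lattice. Condition on the $V_e$ in the planes, expand the factors of the plaquettes in the planes, and integrate over the other $V_e$. Since $\nu$ is invariant under inversion, the two halves give mirror images of each other. Thus $\E\prod_p\alpha_pe^{-J'\sigma_p}$ is a non-negative mixture of products of a real function of the spins on one side with its reflection.

The spin weight is therefore a nearest neighbor ferromagnet with coupling $J'$ times a reflection positive weight. For such weights, Gaussian domination~\cite{fss,fils} gives the infrared bound $0\leq\hat\Gamma_L(k)\leq C|k|^{-2}$ for the torus two-point function at non-zero momenta $k\in[-\pi,\pi]^3$.

Let $\varphi_R$ be the Fourier transform of the uniform probability measure on $Q_R$. The zero mode cancels in $A_R-A_{R'}$, so letting $L\to\infty$ gives
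\[
A_R-A_{R'}\leq C\int_{[-\pi,\pi]^3}|\varphi_R(k)|^2|k|^{-2}\,dk\leq C'/R .
\]
Let $R'\to\infty$ to obtain the upper bound. The lower bound follows from the ergodic theorem and Jensen's inequality.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Proposition~\ref{prop:unique} gives the uniqueness of $\mu_J$. Since limits of Gibbs states are Gibbs states, $\mu_J$ is continuous in $J$. Let
\[
e_J\coloneqq J\sum_{i=1}^d\sigma_0\sigma_{e_i}+\sum_{X\ni0}\Phi_X(J)/|X| ,
\]
and let $P(J)$ be the pressure. Gibbs states are tangent to the pressure, so
\[
\mu_J(e_{J'}-e_J)\leq P(J')-P(J)\leq\mu_{J'}(e_{J'}-e_J).
\]
Hence $P'(J)=\mu_J(\partial_Je_J)$, which is continuous. This proves (i). Parts (ii) and (iii) are Proposition~\ref{prop:div}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:ising} to the potentials of Proposition~\ref{prop:dual}, and define $\beta_c$ by $J(\beta_c)=J_c$. Note that $J(\beta)$ is decreasing and that $J(\beta_W)=J_I$. Part (i) follows at once.

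For $\beta\in(\beta_c,\beta_2]$, the function $\Gamma(x)=\mu_J(\sigma_0\sigma_x)$ decays exponentially. So $m(\beta)>0$ by Proposition~\ref{prop:dual}(iii). If $0<\lambda<\min(m(\beta),1)$, then Theorem~\ref{thm:ising}(ii) and Lemma~\ref{lem:spectral} give
\[
\frac{c}{\beta-\beta_c}\leq\sum_{x\in\Z^3}\Gamma(x)^{1/2}\leq1+\sum_{x\neq0}e^{-\lambda(|x|-1)/4}\leq C\lambda^{-3}.
\]
This proves (ii).

By Lemma~\ref{lem:IR}, $M^2$ is the uniform limit of the continuous functions $A_R$, so $M$ is continuous. It vanishes for $\beta>\beta_c$, and hence also at $\beta_c$. This proves (iii).

Theorem~\ref{thm:ising}(iii) gives $\limsup_{\kappa\to\infty}\beta_c(\kappa)\leq\beta_W$. Now fix $\beta'<\beta_W$, and suppose that $M=0$ at points $(\beta^{(n)},\kappa^{(n)})$ with $\beta^{(n)}\in[\beta_1,\beta']$ and $\kappa^{(n)}\to\infty$. Along a subsequence, the spin measures converge to a translation invariant Gibbs state of the unperturbed Ising model at some $J>J_I$. By Lemma~\ref{lem:IR}, this state satisfies $A_R\leq C/R$ for all $R$. But by Proposition~\ref{prop:unique} it has the same two-point function as the plus state, which has long range order. This is a contradiction.

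Thus $M>0$ on $[\beta_1,\beta']$ for all large $\kappa$, and in particular $\beta_c(\kappa)>\beta'$. This proves (iv), and shows that $\beta_c\in(\beta_1,\beta_2)$ once $\kappa_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Let $\E$ denote expectation for independent $U_e$ with law proportional to $e^{\kappa U_e}$. Write
\[
e^{\beta U_p}=e^\beta(1+\gamma_p),\qquad e^{\beta\sigma_xU_{xy}\sigma_y}=e^{\beta\sigma_x\sigma_y}(1+\gamma_{xy}).
\]
For $\beta$ in a bounded complex neighborhood of $[\beta_1,\beta_2]$, each $\gamma$ is bounded, and it vanishes unless one of its at most four edge variables equals $-1$. Call two factors adjacent if they share an edge variable. As in the proof of Proposition~\ref{prop:dual}, $\E\prod(1+\gamma)$ is a polymer partition function with $|w(P)|\leq\eta^{|P|}$, where $\eta\to0$ as $\kappa\to\infty$.

Clusters that contain no boundary factor $\gamma_{xy}$ do not depend on $\sigma$. To any other cluster $\mathcal C$, assign the projection $X$ of its vertices onto the boundary. This set is connected and has at most $4|\mathcal C|$ elements. If $x\in X$, then $\mathcal C$ contains a boundary factor within distance $|\mathcal C|$ of $x$, and the number of choices for that factor is polynomial in $|\mathcal C|$.

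By Lemma~\ref{lem:KP} and Cauchy's estimate, the law of $\sigma$ is therefore a perturbed Ising model on $\mathbb T^3_L$ with $J=\beta$. Its potential converges term by term as $L\to\infty$, and $\|\Phi^L\|_b+\|\partial_\beta\Phi^L\|_b\leq\varepsilon$ for all large $\kappa$, uniformly in $L$. Every limit point of these laws is a translation invariant and flip invariant Gibbs state of the limiting model. The result now follows from Theorem~\ref{thm:ising} with $d=3$, $J_0=\beta_1$ and $J_1=\beta_2$.
\end{proof}

\end{document}
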